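# A sharp stability criterion for nonisentropic affine motions of a gas with vacuum boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth affine solutions of the three-dimensional nonisentropic Euler equations with physical vacuum are nonlinearly stable. If the density vanishes like the power $\sigma$ of the distance to the boundary, the motion $A(t)y$ is stable if and only if $\sigma(\gamma-1)\ge1$ and $\det A(t)\sim1+t^3$. The second condition is automatic for $\gamma\le2$. Without symmetry, stability was known only in the bounded entropy case $\sigma(\gamma-1)=1$. We perturb the domain, density, entropy and velocity independently, and we prove stability of every expanding solution, affine or not. For $\sigma(\gamma-1)<1$, generic smooth data have no regular solution on any time interval.

## 1. Introduction

An ideal gas with adiabatic constant $\gamma>1$, occupying a bounded region $\Omega(t)\subset\mathbb R^3$, obeys
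$$\rho(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla p=0,\quad \partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\quad \partial_tS+\mathbf u\cdot\nabla S=0,\quad p=\rho^\gamma e^S.\tag{1.1}$$
The boundary moves with the gas and $p$ vanishes there. The physical vacuum condition asks that $p/\rho$ be comparable to the distance $d$ to $\partial\Omega(t)$. This leaves the decay rate of the density free. For any $\sigma\ge0$ one may have
$$\rho\sim d^\sigma,\qquad p\sim d^{\sigma+1},\qquad e^S\sim d^{-\beta},\qquad \beta:=\sigma(\gamma-1)-1.\tag{1.2}$$
The entropy is bounded only when $\beta=0$.

We recall the closest results. For isentropic gases, local well-posedness is due to Coutand–Shkoller [4] and Jang–Masmoudi [10]; see also Ifrim–Tataru [9]. Liu–Luo [14] treat variable but bounded entropy. Global solutions driven by expansion go back to Serre [19] and Grassin [6]. Sideris [21] constructed global affine solutions with physical vacuum for every $\sigma>0$. The isentropic ones are stable by Hadžić–Jang [8] and Shkoller–Sideris [20]. Parmeshwar–Hadžić–Jang [16] obtained isentropic expanding solutions of small density.

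Rickard–Hadžić–Jang [18] proved global existence near the affine motions with $\beta=0$ and $\det A\sim1+t^3$. In their theorem the Lagrangian density and entropy are those of the affine motion. With unbounded entropy, the only stability theorem we know is Rickard's [17], for $\sigma=0$ in spherical symmetry. He imposes symmetry to avoid a loss of weight in the vorticity equation.

Here we treat all $\sigma\ge0$ without symmetry. The threshold $\beta=0$ is Schwarzschild's criterion for convection, applied at the vacuum boundary. Its role for linear waves in an atmosphere is classical [11]; see [15] for a mathematical study of stratified atmospheres.

### 1.1 Nonisentropic Affine Motion

On the unit ball put $w=1-|y|^2$. Given $\delta>0$ and a positive $\phi\in C^\infty[0,1]$, let
$$a=\phi(|y|^2),\qquad b=\frac\delta2\int_0^1x^\sigma\phi(1-xw)\,dx .$$
These functions are smooth and positive on the closed ball, and $\nabla(bw^{\sigma+1})=-\delta y\,aw^\sigma$. Hence the flow $x=A(t)y$, with $\rho=aw^\sigma/\det A$ and $p=bw^{\sigma+1}/(\det A)^\gamma$, solves (1.1) when
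$$A''=\delta(\det A)^{1-\gamma}A^{-\top},\qquad \det A>0.\tag{1.3}$$
These are the affine motions of [21] with smooth profile. Set
$$\kappa=3(\gamma-1).$$

Sideris [21] showed that the expansion has full rank for $\gamma<2$ and can degenerate for $\gamma>2$. We need the following form of this fact.

**Lemma 1.1.** *Every solution of (1.3) is global, and exactly one of the following holds for $t\ge0$.*

*(a) $\det A\sim1+t^3$, and $A(t)/t$ has an invertible limit.*

*(b) $A(t)e$ is bounded for some unit vector $e$, and $\det A=O(t^2)$.*

*Case (b) requires $\gamma>2$, and occurs only for a null set of $(A(0),A'(0))$.*

*Proof.* Put $W=\frac{\delta}{\gamma-1}(\det A)^{1-\gamma}$. Conservation of $\frac12|A'|^2+W$ gives global existence and bounds $A'$. For a unit vector $e$, the function $r=|Ae|$ satisfies $rr''\ge\delta(\det A)^{1-\gamma}$, so it is convex.

If $|A^{-1}|\le C/(1+t)$, then $A''=O(t^{-1-\kappa})$ and (a) follows. Otherwise $|A(t_n)e_n|=o(t_n)$ for some $t_n\to\infty$ and unit vectors $e_n\to e$. Convexity gives $|A(t)e|\le|A(0)e|$ for all $t\ge0$, which is (b). In that case $r''\ge c(1+t)^{2-2\gamma}$. A bounded convex function has $\int^\infty tr''dt<\infty$, so $\gamma>2$.

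Let $\gamma>2$ and $B=A-tA'$. Then $(\frac12|B|^2+t^2W)'=(2-\kappa)tW\le0$. The data of type (b) form a closed set. On a compact subset of it, $B$ and $A'$ are uniformly bounded and $|A'e|\le C/t$, so $|\det A'|\le C/t$. Thus $(B(t),A'(t))$ lies in a set whose measure tends to zero. The map $(A(0),A'(0))\mapsto(B(t),A'(t))$ preserves measure, so the compact subset is null. ∎

## 2. Formulation and Main Results

### 2.1 Lagrangian Coordinates

Let $\Omega$ be a smooth bounded domain. Fix $w\in C^\infty(\overline\Omega)$, positive in $\Omega$, with $w=0$ and $\nabla w\ne0$ on $\partial\Omega$.

A *datum* is a quadruple $(a,b,\zeta_0,\zeta_1)$ of smooth functions on $\overline\Omega$, where $a,b>0$ and $\zeta_0$ is an orientation-preserving embedding. For the flow map $\zeta$ put $J=\det D\zeta$. Then $\rho\circ\zeta=aw^\sigma/J$ and $p\circ\zeta=bw^{\sigma+1}J^{-\gamma}$, and (1.1) becomes
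$$\zeta_{tt}+\mathcal F(\zeta)=0,\qquad \mathcal F(\zeta)=\frac{J}{aw^\sigma}(D\zeta)^{-\top}\nabla\big(bw^{\sigma+1}J^{-\gamma}\big),\qquad(\zeta,\zeta_t)|_{t=0}=(\zeta_0,\zeta_1).\tag{2.1}$$
The force $\mathcal F$ is a smooth function of $(y,D\zeta,D^2\zeta)$ up to the boundary. Solutions are required to be embeddings at each time. Varying the datum varies the domain, density, entropy and velocity independently.

A global smooth solution is *expanding* if $\zeta(t)/t$ converges in $C^\infty(\overline\Omega)$ to an embedding.

To allow a small pressure, replace $b$ by $\nu b$ with $0<\nu\le1$. Put $\zeta=(1+t)\eta$ and $\tau=\log(1+t)$. Then (2.1) reads
$$\Phi(\eta):=\mathcal T\eta+\omega\,\mathcal F(\eta)=0,\qquad \mathcal T=\partial_\tau^2+\partial_\tau,\qquad \omega=\nu e^{-\kappa\tau}.\tag{2.2}$$

### 2.2 Notation

We write $\langle\cdot,\cdot\rangle_{(\sigma)}$ and $\|\cdot\|_{(\sigma)}$ for the inner product and norm of $L^2(w^\sigma dy)$. For a vector field $X$ put $X^\perp=X\cdot\nabla w$. Fix a smooth field $\mathbf n$ with $\mathbf n\cdot\nabla w=1$ near $\partial\Omega$, and let $\partial_w=\mathbf n\cdot\nabla$.

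A smooth vector field $Z$ is *conormal* if it is tangent to $\partial\Omega$, that is, if $Zw=h_Zw$ with $h_Z$ smooth. Fix finitely many such fields that generate all the others over $C^\infty(\overline\Omega)$. The symbol $Z^I$ denotes a product of $|I|$ factors taken from these fields and $\partial_\tau$.

The symbol $\mathcal D^k$ denotes an operator of order at most $k$ built from spatial conormal fields and smooth time-independent coefficients. We have
$$w\nabla\in\mathcal D^1,\qquad \partial_w\mathcal D^k\subset\mathcal D^k\partial_w+\mathcal D^k,\qquad \mathcal D^kw=w\mathcal D^k,\qquad [Z,w\partial_w]\in w\mathcal D^1.\tag{2.3}$$

### 2.3 High-order Quantities

Let $\mu=\min(\frac12,\frac\kappa4)$. On $[0,\infty)\times\overline\Omega$ define
$$\|u\|_k=\max_{|\alpha|\le k}\sup e^{\mu\tau}|\partial^\alpha_{\tau,y}u|,\qquad |u|_s=\max_{|I|+11j\le s}\sup e^{\mu\tau}|Z^I\partial_w^ju|.$$
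Thus $|u|_k\lesssim\|u\|_k\lesssim|u|_{11k}$. Let $\mathcal Y$ be the space on which all these norms are finite. Let $\mathcal Y_0$ consist of its elements that vanish to infinite order at $\tau=0$, extended by zero to $\tau<0$.

### 2.4 Main Theorems

An affine motion is *stable* if, for all $m$ and $\varepsilon>0$, every datum in some $C^\infty$-neighborhood of its own has a global smooth solution with
$$\sup_{t\ge0}\|A(t)^{-1}\zeta(t)-\mathrm{id}\|_{C^m}\le\varepsilon .$$

**Theorem 2.1.** *Let $\gamma>1$ and $\sigma\ge0$. An affine motion is stable if and only if $\sigma(\gamma-1)\ge1$ and $\det A\sim1+t^3$. In particular, for $\gamma\le2$ it is stable if and only if $\sigma(\gamma-1)\ge1$.*

This follows from two theorems that hold on any domain.

**Theorem 2.2.** *Suppose $\sigma(\gamma-1)\ge1$.*

*(i) Every datum has a unique smooth local solution. On compact intervals of existence, the solution depends continuously on $(\zeta_0,\zeta_1)$ in $C^\infty$.*

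*(ii) For every $m$ there is $k=k(m,\sigma)$ with the following property. If $\bar\zeta$ is expanding and $\varepsilon>0$, then every datum sufficiently $C^k$-close to that of $\bar\zeta$ has an expanding solution, and*
$$\sup_{t\ge0}\big((1+t)^{-1}\|\zeta-\bar\zeta\|_{C^m}+\|\zeta_t-\bar\zeta_t\|_{C^m}\big)\le\varepsilon .$$

*(iii) If $(1-x)\zeta_0+x\zeta_1$ is an embedding for all $x\in[0,1]$, then $(a,\nu b,\zeta_0,\zeta_1)$ has an expanding solution for all small $\nu>0$.*

*For every expanding solution, $\zeta_t$ converges in each $C^m$ at the rate $O(t^{-3(\gamma-1)})$.*

**Theorem 2.3.** *Suppose $0\le\sigma<1/(\gamma-1)$. Fix $a$, $b$ and an integer $m\ge(11+\sigma)/2$. The pairs $(\zeta_0,\zeta_1)$ for which (2.1) has a $C^m$ solution on $[0,T]\times\overline\Omega$, for some $T>0$, form a meagre set in $C^\infty$.*

In particular, the stability theorem of [17] fails without symmetry. The condition on $\det A$ also cannot be dropped, even if one asks only for global existence.

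**Proposition 2.4.** *Suppose $\sigma(\gamma-1)\ge1$. Let $A$ be of type (b), with $\int_0^\infty(\det A)^{(1-\gamma)/2}|A^{-1}|\,dt<\infty$. Then there are data arbitrarily $C^\infty$-close to the affine datum that have no global smooth solution. Such $A$ exist for every $\gamma>2$.*

**Remark.** We work with smooth data and lose finitely many derivatives, whereas the estimates of [18] for $\beta=0$ lose none. If $A$ is of type (b) and the integral above diverges, we prove instability but not breakdown.

Theorem 2.2 rests on the next statement, proved in Sections 3–5.

**Proposition 2.5.** *Let $\beta\ge0$ and $m\in\mathbb N$. There is $k=k(m,\sigma)$ such that for all $R,\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Let $0<\nu\le1$, and let $a,b,\bar\eta$ be smooth, with $\bar\eta_\tau\in\mathcal Y$ and*
$$a,\ b,\ \det D\bar\eta\ge1/R,\qquad\|(a,b,\bar\eta(0))\|_{C^k}+\|\bar\eta_\tau\|_k\le R.$$
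*Suppose $f_*\in\mathcal Y$ and smooth $\eta_0,\eta_1$ satisfy*
$$\|\Phi(\bar\eta)-f_*\|_k+\|(\eta_0,\eta_1)-(\bar\eta,\bar\eta_\tau)(0)\|_{C^k}\le\varepsilon'.$$
*Then $\Phi(\eta)=f_*$ has a smooth solution with Cauchy data $(\eta_0,\eta_1)$, such that $\eta_\tau\in\mathcal Y$ and $\|\partial_\tau(\eta-\bar\eta)\|_m\le\varepsilon$.*

*Proof of Theorem 2.2.* Uniqueness is part of Lemma 3.3. The maps constructed below are embeddings because they are $C^1$-close to a compact family of embeddings.

(i) By Borel's lemma, choose $\bar\eta$ with the given Cauchy data and with $\Phi(\bar\eta)$ vanishing to infinite order at $\tau=0$. After a cutoff in time, $\bar\eta$ stays $C^1$-close to $\zeta_0$ and is eventually constant. Apply Proposition 2.5 with $f_*=(1-\chi(\tau/T))\Phi(\bar\eta)$, where $\chi$ is a cutoff equal to $1$ near $0$ and $T$ is small. For continuous dependence, extend a given solution to an eventually constant $\bar\eta$ with positive Jacobian, and take $f_*=\Phi(\bar\eta)$.

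(ii) For an expanding solution, (2.2) gives $\bar\eta_\tau\in\mathcal Y$. A small change of $(a,b)$ makes $\Phi(\bar\eta)$ small. Take $f_*=0$.

(iii) Take $\bar\eta=\zeta_1+e^{-\tau}(\zeta_0-\zeta_1)$ and $f_*=0$. Then $\mathcal T\bar\eta=0$, so $\Phi(\bar\eta)=O(\nu)$.

The rate follows from $\zeta_{tt}=-\nu(1+t)^{-1-\kappa}\mathcal F(\eta)$. ∎

*Proof of Theorem 2.1.* If $\beta\ge0$ and $A$ is of type (a), apply Theorem 2.2(ii) and the bound $|A^{-1}|\lesssim(1+t)^{-1}$. If $\beta<0$, Theorem 2.3 and Baire's theorem give arbitrarily close data with no solution. If $\beta\ge0$ and $A$ is of type (b), Lemma 1.1 gives motions $\tilde A$ of type (a) with arbitrarily close data. For these $\det(A^{-1}\tilde A)\to\infty$, which by uniqueness excludes stability. ∎

We make no curl estimates. After the variation is pulled back by the flow, as in Lindblad [12], the principal spatial operator is independent of the solution. It is nonnegative exactly when $\beta\ge0$, and it commutes well with conormal fields.

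Each normal derivative is first estimated with a loss in time, which a second energy estimate removes. That estimate raises the power of $w$, as in [10], and uses the damping due to expansion, as in [8, 20]. A Nash–Moser iteration in anisotropic norms, in the spirit of [23], absorbs the loss of conormal derivatives. Theorem 2.3 uses logarithmic convexity [1]. For ill-posedness caused by a Rayleigh–Taylor interface, see [7].

## 3. The Linearized Equation

Define
$$\pi X=\gamma w\operatorname{div}X+(\sigma+1)X^\perp,\qquad\mathcal L_\sigma X=-\nabla(\pi X)-\beta(\operatorname{div}X)\nabla w .$$
When $\sigma$ is replaced by $\sigma+j$, both $\pi$ and $\beta$ change accordingly.

**Lemma 3.1.** *Put $M=D\eta$, $J=\det M$, $N=b^{-1/\gamma}M$ and $g=a^{-1}b^{1-1/\gamma}J^{1-\gamma}$. Then*
$$M^\top\mathcal F'(\eta)(NX)=g\,(\mathcal L_\sigma X+C_0X+B_2\pi X),$$
*where $C_0$ and $B_2$ are smooth functions of $y\in\overline\Omega$ and of the spatial derivatives of $\eta$ of order one to three.*

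*Proof.* Let $\rho_0=aw^\sigma$, $p=bw^{\sigma+1}J^{-\gamma}$, $V=b^{-1/\gamma}X$ and $\xi=MV$. The variations of $J$ and $p$ in the direction $\xi$ satisfy
$$\delta J=\operatorname{div}(JV),\qquad \delta p-V\cdot\nabla p=-J^{-\gamma}b^{1-1/\gamma}w^\sigma\pi X.$$
Vary the identity $M^\top\mathcal F=\rho_0^{-1}J\nabla p$, and use $(D\xi)^\top\mathcal F=\nabla(\xi\cdot\mathcal F)-(D\mathcal F)^\top\xi$. This gives
$$M^\top\delta\mathcal F=\frac J{\rho_0}\nabla(\delta p-V\cdot\nabla p)+\frac{\operatorname{div}(JV)}{\rho_0}\nabla p-(V\cdot\nabla p)\nabla\frac J{\rho_0}+(D\mathcal F)^\top\xi .$$
We work modulo smooth multiples of $X$ and $\pi X$; note that $w\operatorname{div}X$ is of this form. The first three terms are then $g$ times
$$-\nabla\pi X-\sigma\frac{\pi X}{w}\nabla w,\qquad(\sigma+1)(\operatorname{div}X)\nabla w,\qquad\sigma(\sigma+1)\frac{X^\perp}{w}\nabla w .$$
These three expressions add up to $\mathcal L_\sigma X$. ∎

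Consequently $\Phi'(\eta)(NX)=f$ is equivalent to
$$G\,\mathcal TX+B_1X_\tau+B_0X+\omega(\mathcal L_\sigma X+B_2\pi X)=\tilde f,\tag{3.1}$$
where
$$G=ab^{-1}J^{\gamma-1}M^\top M,\quad B_1=2g^{-1}M^\top N_\tau,\quad B_0=g^{-1}M^\top\mathcal TN+\omega C_0,\quad\tilde f=g^{-1}M^\top f.$$

For $\sigma>0$, integration by parts with $\operatorname{div}(w^\sigma Y)=\gamma^{-1}w^{\sigma-1}(\pi Y+\beta Y^\perp)$ gives
$$Q(X,Y):=\langle\mathcal L_\sigma X,Y\rangle_{(\sigma)}=\frac1\gamma\int_\Omega w^{\sigma-1}\big(\pi X\,\pi Y+(\sigma+1)\beta X^\perp Y^\perp\big)dy.\tag{3.2}$$
If $\beta\ge0$, then $\sigma>0$ and $Q(X,X)\gtrsim\|\pi X\|_{(\sigma)}^2$.

For a spatial conormal field $Z$ put $\check Z=Z-DZ$ and $\hat Z=Z+(DZ)^\top-h_Z$. Let $PX=X-X^\perp\mathbf n$ and $\mathcal B_\sigma=(w\partial_w+\sigma+1)\partial_w$.

**Lemma 3.2.** *We have*
$$\hat Z\mathcal L_\sigma=\mathcal L_\sigma\check Z+\mathcal D^1,\tag{3.3}$$
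$$\mathbf n\cdot\mathcal L_\sigma X=-\gamma\mathcal B_\sigma X^\perp+\mathcal D^2X,\qquad P^\top\mathcal L_\sigma X=\mathcal D^2X^\perp+w\mathcal D^2X,\tag{3.4}$$
$$\partial_w^j\mathcal L_\sigma=\mathcal L_{\sigma+j}\partial_w^j+\sum_{i\le j}\mathcal D^2\partial_w^i .\tag{3.5}$$

*Proof.* Since $\check ZX=[Z,X]$,
$$Z\operatorname{div}X=\operatorname{div}\check ZX+X\cdot\nabla\operatorname{div}Z,\qquad Z(X^\perp)=(\check ZX)^\perp+h_ZX^\perp+wX\cdot\nabla h_Z.$$
Hence $Z\pi X=\pi\check ZX+h_Z\pi X+w\mathcal D^0X$. Together with $(Z+(DZ)^\top)\nabla\varphi=\nabla Z\varphi$, this gives (3.3).

The components of $P^\top\nabla$ are conormal, and $P^\top\nabla w$ vanishes near $\partial\Omega$. Also
$$\operatorname{div}X=\partial_wX^\perp+\mathcal D^1X,\qquad\pi X=(\gamma w\partial_w+\sigma+1)X^\perp+w\mathcal D^1X.\tag{3.6}$$
Since $\gamma+\sigma+1+\beta=\gamma(\sigma+1)$, we obtain (3.4).

It follows that $\mathcal L_\sigma X=-\gamma(\mathcal B_\sigma X^\perp)\nabla w+\mathcal D^2X$. Now $\mathcal B_\sigma\in\mathcal D^1\partial_w$ and $\partial_w\mathcal B_\sigma=\mathcal B_{\sigma+1}\partial_w+\mathcal D^1\partial_w$. With (2.3) this proves (3.5) for $j=1$, and the general case follows by induction. ∎

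**Lemma 3.3.** *Let $\sigma\ge0$ and $m\ge(11+\sigma)/2$. Let $\zeta,\bar\zeta$ solve (2.1) with the same $a,b$. Suppose both have $W^{m,\infty}([0,T]\times\Omega)$ norm at most $R$ and Jacobian at least $1/R$. Build $N,G$ from $\bar\zeta$ and write $\zeta-\bar\zeta=NX$. Then*
$$\|GX_{tt}+\mathcal L_\sigma X\|_{(\sigma)}\le C_R\big(\|X\|_{(\sigma)}+\|X_t\|_{(\sigma)}+\|\pi X\|_{(\sigma)}\big).\tag{3.7}$$
*If $\beta\ge0$ and the data agree, then $\zeta=\bar\zeta$.*

*Proof.* The difference $\xi=\zeta-\bar\zeta$ satisfies $\xi_{tt}+\mathcal F'(\bar\zeta)\xi=O(\|\xi\|_{C^2}^2)$. For small $r$, every point lies within distance $r$ of a ball of radius $cr$ on which $w\ge cr$. Comparing $\xi$ with its Taylor polynomial on that ball gives
$$\|\xi\|_{C^2}\lesssim r^{-(7+\sigma)/2}\|\xi\|_{(\sigma)}+r^{m-2}\|\xi\|_{W^{m,\infty}}.$$
Since $m-2\ge(7+\sigma)/2$, optimizing in $r$ yields $\|\xi\|_{C^2}^2\le C_R\|\xi\|_{(\sigma)}$. Now (3.7) follows from Lemma 3.1. For uniqueness, apply Gronwall's inequality to $\langle GX_t,X_t\rangle_{(\sigma)}+Q(X,X)+\|X\|_{(\sigma)}^2$. ∎

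## 4. Energy Estimates

In this section $\beta\ge0$, $\lambda\ge1$, and $\bar\eta$ is as in Proposition 2.5. We linearize at $\eta=\bar\eta+u$, assuming
$$u(0)=0,\qquad\det D\eta\ge\frac1{2R},\qquad|u_\tau|_s\le C_s\lambda^{(s-44)_+}\quad\text{for all }s.\tag{4.1}$$
Constants never depend on $\lambda$ or $\nu$. Each constant depends on only finitely many of the bounds for $a,b,\bar\eta,u$.

**Proposition 4.1.** *For $f\in\mathcal Y_0$, the equation $\Phi'(\eta)\xi=f$ has a smooth solution vanishing for $\tau\le0$. There are numbers $c$ and $r(s)$, depending only on $\sigma$ and on $(s,\sigma)$ respectively, such that*
$$|\xi_\tau|_s\le C_s\,\lambda^{\frac{12}{11}s+c}\max_{s'\le r(s)}\lambda^{-s'}|f|_{s'} .\tag{4.2}$$

Call a coefficient $q$ *regular* if $|Z^I\partial_w^jq|\le C_{I,j}\lambda^{(|I|+11j-11)_+}$ for all $I,j$. Smooth functions of regular coefficients are regular. By (4.1), the following are regular:
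$$G^{\pm1},\quad N,\quad g^{-1}M^\top,\quad B_2,\quad e^{\mu\tau}(G_\tau,\,N_\tau,\,B_0,\,B_1,\,\Phi(\eta)).$$
The operator $w^jZ^I\partial_w^j$ is conormal of order $|I|+j$, so it gives a second bound for $Z^I\partial_w^jq$. The geometric mean of the two bounds is
$$w^{j/2}|Z^I\partial_w^jq|\lesssim\lambda^{|I|+6(j-1)}\qquad(j\ge1).\tag{4.3}$$

Write $v\in O_j(\Lambda)$ if, for all $I$ and $\tau$,
$$\|Z^Iv(\tau)\|_{(\sigma+j)}\le C_I\Lambda\lambda^{|I|}e^{-\mu\tau}.$$
In every implication below, finitely many of the conclusions require only finitely many of the hypotheses. This determines $r(s)$. We use three rules.

- A conormal or time derivative maps $O_j(\Lambda)$ to $O_j(\lambda\Lambda)$, and $O_j(\Lambda)\subset O_{j+1}(\Lambda)$.
- For regular $q$, (4.3) gives $(\partial_w^iq)\,O_j(\Lambda)\subset O_{j+i}(\lambda^{6(i-1)_+}\Lambda)$.
- If $v$ vanishes for $\tau\le0$ and $v_\tau\in O_j(\Lambda)$, then $e^{-\mu\tau}v$ and $\omega v$ lie in $O_j(\Lambda)$.

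### 4.1 Conormal Derivatives

**Lemma 4.2.** *Let $U$ be smooth and vanish for $\tau\le0$. Suppose it solves (3.1) with $\sigma+j$ in place of $\sigma$, with or without the term $B_2$, and with right side in $O_j(\Lambda)$. Then $U_\tau\in O_j(\Lambda)$.*

*Proof.* All norms and forms in this proof refer to $\sigma+j$. For $Z=\partial_\tau$ put $\hat Z=\partial_\tau+\kappa$ and $\check Z=\partial_\tau$, so that $\hat Z\,\omega\mathcal L=\omega\mathcal L\check Z$.

We argue by induction on $n=|I|$. Let $I$ contain $i$ time derivatives and $l(I)$ spatial ones, and put $U_I=\check Z^IU$. Applying $\hat Z^I$ gives
$$G\big(\partial_\tau^2+(1+i\kappa)\partial_\tau\big)U_I+\omega\mathcal LU_I=R_I.$$
We claim that, with sums over $|I'|=n$,
$$\|R_I\|\lesssim\omega\|\pi U_I\|+\sum_{l(I')<l(I)}\|\partial_\tau U_{I'}\|+e^{-\mu\tau}\sum_{I'}\big(\|U_{I'}\|+\|\partial_\tau U_{I'}\|\big)+\Lambda\lambda^ne^{-\mu\tau}.$$

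To see this, consider first the commutator with $G\mathcal T$. Removing one spatial derivative from $U$ leaves a bounded multiple of $\partial_\tau^2Z^{I''}U$ with $|I''|=n-1$. Such terms give the first sum. Removing one time derivative gives $i(\kappa G+G_\tau)\partial_\tau U_I$, whose first part was moved to the left side.

By (3.3) and $\pi\in\mathcal D^1$, the commutators with $\omega\mathcal L$ and $\omega B_2\pi$ have order at most $n$. They carry the factor $\omega\le e^{-\mu\tau}$, and their top-order coefficients are bounded.

Every remaining commutator term is $Z^{I''}U_\tau$ or $e^{-\mu\tau}Z^{I''}U$ with $|I''|<n$, multiplied by $O(\lambda^{n-|I''|})$. The induction hypothesis bounds these, which proves the claim.

Let $E_I=\langle G\partial_\tau U_I,\partial_\tau U_I\rangle+\omega Q(U_I,U_I)$. Since $Q\ge0$ and $\min(2,\kappa)=4\mu$,
$$E_I'\le-4\mu E_I+Ce^{-\mu\tau}E_I+C\|R_I\|E_I^{1/2}.$$
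Moreover $\omega\|\pi U_I\|\lesssim e^{-\mu\tau}E_I^{1/2}$ and $\|U_I\|\lesssim\int_0^\tau E_I^{1/2}$. Put $z=e^{\mu\tau}\sum_{|I|=n}\varrho^{l(I)}E_I^{1/2}$. For small $\varrho>0$ the damping absorbs the first sum, and
$$z'\le-\tfrac\mu2z+Ce^{-\mu\tau}z+C\int_0^\tau e^{-\mu\tau'}z\,d\tau'+C\Lambda\lambda^n .$$
Hence $z(\tau)\lesssim\Lambda\lambda^n+\int_0^\tau e^{-\mu\tau'}z\,d\tau'$. Gronwall's inequality gives $z\lesssim\Lambda\lambda^n$. ∎

### 4.2 Normal Derivatives

Take the scalar product of (3.1) with $\mathbf n$ and apply $\partial_w^j$. By (3.4),
$$(w\partial_w+\sigma+j+1)\,\omega\partial_w^{j+1}X^\perp=R_j,\tag{4.4}$$
where
$$R_j=\gamma^{-1}\partial_w^j\big[\mathbf n\cdot(G\mathcal TX+B_1X_\tau+B_0X+\omega B_2\pi X-\tilde f)\big]+\omega\sum_{i\le j}\mathcal D^2\partial_w^iX.$$

Next, the matrix $\tilde G=P^\top GP+\nabla w\otimes\nabla w$ is uniformly positive, and
$$\tilde G\mathcal TX=P^\top G\mathcal TX+(\nabla w-P^\top G\mathbf n)\mathcal TX^\perp.$$
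Applying $P^\top$ to (3.1) and using (3.4) and (3.6), we obtain
$$\mathcal TX+b_1X_\tau+b_0X=q\tilde f+q\,\mathcal TX^\perp+\omega\big(q\,\mathcal D^2X^\perp+q\,w\mathcal D^2X\big).\tag{4.5}$$
Here $e^{\mu\tau}b_0$, $e^{\mu\tau}b_1$ and the various coefficients $q$ are regular, and each term may stand for a finite sum.

**Lemma 4.3.** *Let $X$ be a smooth solution of (3.1) vanishing for $\tau\le0$. If $\partial_w^j\tilde f\in O_j(\Lambda\lambda^{6j})$ for all $j$, then*
$$\partial_w^jX_\tau\in O_j(\Lambda_j),\qquad\Lambda_j:=\Lambda\lambda^{6j+2}.$$

*Proof.* The case $j=0$ follows from Lemma 4.2. Assume the claim up to $j$.

*Step 1: the normal component.* Let $\psi=\omega\partial_w^{j+1}X^\perp$. The three rules give $R_j\in O_j(\lambda^2\Lambda_j)$ and $w\psi\in O_j(\lambda\Lambda_j)$. With $d=\sigma+j+1$, integration by parts in $L^2(w^{\sigma+j})$ gives
$$\langle(w\partial_w+d)v,v\rangle=\tfrac d2\|v\|^2+O(\|v\|\,\|wv\|).$$
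Apply this to $v=Z^I\psi$. By (2.3), the commutator $[Z^I,w\partial_w]\psi$ is a conormal operator of order $|I|$ applied to $w\psi$. Therefore $\psi\in O_j(\lambda^2\Lambda_j)$.

*Step 2: all components, with a loss in time.* Let $U=\partial_w^{j+1}X$. Applying $\partial_w^{j+1}$ to (4.5) gives
$$\mathcal TU+b_1U_\tau+b_0U=\tilde R,\qquad\omega\tilde R\in O_{j+1}(\lambda^4\Lambda_j).$$
Indeed, the terms containing $\partial_w^{j+1}X^\perp$ cost two derivatives of $\psi$. The source lies in $O_{j+1}(\Lambda\lambda^{6j+6})=O_{j+1}(\lambda^4\Lambda_j)$. All other terms involve only $\partial_w^iX$ with $i\le j$ and at most three further conormal or time derivatives, because
$$\partial_w^{j+1}w\mathcal D^2\subset\sum_{i\le j}\mathcal D^3\partial_w^i .$$

The coefficients $b_0,b_1$ are integrable in time, so $|U|+|U_\tau|\lesssim\int_0^\tau|\tilde R|$ pointwise in $y$. The same argument applies inductively to $Z^IU$. Since $\kappa>\mu$, we have $\omega(\tau)\int_0^\tau\omega^{-1}e^{-\mu\tau'}d\tau'\lesssim e^{-\mu\tau}$. Hence
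$$\omega U\in O_{j+1}(\lambda^4\Lambda_j).\tag{4.6}$$

*Step 3: removing the loss.* By (3.5),
$$\begin{aligned}G\mathcal TU+B_1U_\tau+B_0U+\omega\mathcal L_{\sigma+j+1}U={}&\partial_w^{j+1}(\tilde f-\omega B_2\pi X)+\omega\sum_{i\le j+1}\mathcal D^2\partial_w^iX\\&-[\partial_w^{j+1},G\mathcal T+B_1\partial_\tau+B_0]X.\end{aligned}$$
On the right, $U$ appears only with the factor $\omega$ and at most two conormal derivatives. By (4.6) and the induction hypothesis, the right side lies in $O_{j+1}(\lambda^6\Lambda_j)=O_{j+1}(\Lambda_{j+1})$. Lemma 4.2 completes the induction. ∎

### 4.3 Existence and Smoothness

**Lemma 4.4.** *For $\tilde f\in\mathcal Y_0$, equation (3.1) has a smooth solution vanishing for $\tau\le0$.*

*Proof.* Fix $T$. Let $\mathcal V\subset L^2(w^\sigma)$ be the completion of the smooth fields on $\overline\Omega$ in the norm $(\|X\|_{(\sigma)}^2+Q(X,X))^{1/2}$. In weak form, (3.1) is an abstract wave equation. Its mass and stiffness forms are symmetric and positive, and its lower-order operators are bounded, with $\pi:\mathcal V\to L^2(w^\sigma)$.

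We use Galerkin's method and differentiation in time, as in [13, Ch. 3, §8]. For every source in $C^\infty([0,T];\mathcal V')$ vanishing to infinite order at $0$, they give a unique solution in $C^\infty([0,T];\mathcal V)$ vanishing to infinite order at $0$. It depends continuously on the source.

*Conormal regularity.* We use Angenent's parameter trick [2]. Let $\Theta_h=e^{h_1Z_1}\circ\dots\circ e^{h_lZ_l}$ be a composition of conormal flows, and let $X_h=\Theta_h^*X$. Then $w\circ\Theta_h=k_hw$ with $k_h$ smooth and positive, and
$$(\pi X)\circ\Theta_h=k_h(\pi X_h+w\mathcal D^0X_h),\qquad X^\perp\circ\Theta_h=k_h(X_h^\perp+w\mathcal D^0X_h).$$
So pullback preserves $\mathcal V$, and $X_h$ solves a problem of the same abstract type. Its bounded forms and its source depend smoothly on $h$. Difference quotients show that $h\mapsto X_h\in C^\infty([0,T];\mathcal V)$ is smooth. Thus $Z^IX\in C([0,T];L^2(w^\sigma))$ for every $I$.

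Let $\mathcal A$ be the class of functions with $|Z^Iv|\le C_Iw^{-(\sigma+1)/2}$ on $[0,T]\times\Omega$ for all $I$. Use collar coordinates $(y',w)$ in which $\mathbf n=\partial_w$. Sobolev embedding in the variables $(y',\log w)$ gives $X\in\mathcal A$.

*Normal regularity.* Suppose $\partial_w^iX\in\mathcal A$ for $i\le j$. Then $R_j\in\mathcal A$, and (4.4) gives, near the boundary,
$$\omega\partial_w^{j+1}X^\perp=\int_0^1x^{\sigma+j}R_j(\tau,y',xw)\,dx+c(\tau,y')\,w^{-\sigma-j-1}.$$
The integral belongs to $\mathcal A$. We show that $c=0$.

For $j\ge1$, the left side is $O(w^{-(\sigma+3)/2})$, which forces $c=0$. For $j=0$, the formula shows that $\omega w^\sigma X^\perp\to-c/\sigma$ as $w\to0$. On the other hand, the map
$$X\mapsto\operatorname{div}(w^\sigma X)=\gamma^{-1}w^{\sigma-1}(\pi X+\beta X^\perp)$$
is continuous from $\mathcal V$ to $L^1$. By density, $\int\operatorname{div}(w^\sigma\varphi X)\,dy=0$ for every $\varphi\in C^\infty(\overline\Omega)$. The divergence theorem then gives $c=0$.

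Thus $\partial_w^{j+1}X^\perp\in\mathcal A$. The ordinary differential equation in Step 2 of Lemma 4.3 now gives $\partial_w^{j+1}X\in\mathcal A$. By induction, every derivative of $X$ is $O(w^{-(\sigma+1)/2})$. Repeated integration in $w$ shows that every derivative is bounded, so $X$ is smooth up to the boundary. ∎

*Proof of Proposition 4.1.* Let $\Lambda$ be the maximum in (4.2). The argument for (4.3) gives $\partial_w^j\tilde f\in O_j(\Lambda\lambda^{6j})$, to the finite order required. So Lemmas 4.3 and 4.4 apply.

Iterating Hardy's inequality gives $\|v\|_{L^2}\lesssim\sum_{l\le n}\|\partial_w^lv\|_{(2n)}$. Take $v=Z^I\partial_w^iX_\tau$ and $n=i+\lceil\sigma\rceil$, so that $2n\ge\sigma+i+n$. Then
$$\|Z^I\partial_w^iX_\tau\|_{L^2}\lesssim\Lambda\lambda^{|I|+12i+6\lceil\sigma\rceil+2}e^{-\mu\tau}.$$
The embedding $H^2\subset L^\infty$ costs a further factor $\lambda^{24}$. Since $|I|+12i\le\frac{12}{11}(|I|+11i)$ and $\xi_\tau=NX_\tau+N_\tau X$, we obtain (4.2) with $c=6\lceil\sigma\rceil+26$. ∎

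## 5. Nonlinear Iteration

Appendix A constructs linear operators $S_\theta$ on $\mathcal Y_0$, for $\theta\ge1$, that commute with $\partial_\tau$ and satisfy
$$|S_\theta v|_s\le C_s\theta^s|v|_0,\qquad\|v-S_\theta v\|_k\le C_{s,k}\theta^{11(k+1)-s}|v|_s\quad(s\ge11(k+1)).\tag{5.1}$$

*Proof of Proposition 2.5.*

**Reduction.** The equation $\Phi(\eta)=f_*$ and the Cauchy data determine a formal Taylor series at $\tau=0$. Fix $k'$. If $k$ is large and $\varepsilon'$ is small, its coefficients up to order $k'+1$ are $C^{k'}$-close to those of $\bar\eta$.

Realize the difference of the two series by Borel's construction, with support in $\tau\le1$. Use a fixed cutoff for the terms up to order $k'+1$, and such short cutoffs for the others that their sum is small in $C^{k'}$. Add the result to $\bar\eta$.

We may therefore assume that $\bar\eta$ has the required Cauchy data. We may also assume that $\Psi(u):=\Phi(\bar\eta+u)-f_*$ satisfies $\Psi(0)\in\mathcal Y_0$, with $\Psi(0)$ small in a prescribed finite norm.

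**Convergence.** Put $r=r(0)$, $q=11(\max(r,m)+4)$ and $\lambda_{n+1}=\lambda_n^{3/2}$. Starting from $u_0=0$, define
$$\Phi'(\bar\eta+u_n)v_n=-\Psi(u_n),\qquad u_{n+1}=u_n+S_{\lambda_{n+1}}v_n,\qquad e_n=\|\Psi(u_n)\|_r .$$
Here $S_\theta v_n$ means $\int_0^\tau S_\theta\partial_\tau v_n$. For suitable $L$ and $\lambda_0$ we prove by induction that
$$e_n\le\lambda_n^{-L},\qquad|\partial_\tau v_l|_0\le\lambda_{l+1}^{-q-1}\quad(l<n).\tag{5.2}$$

If (5.2) holds, then (5.1) gives
$$|\partial_\tau u_n|_s\le C_s\lambda_0^{-1}\lambda_n^{(s-q)_+}.\tag{5.3}$$
For large $\lambda_0$, (4.1) therefore holds with $\lambda=\lambda_n$, and $|\Psi(u_n)|_s\le C_s\lambda_n^s$. Proposition 4.1 yields
$$|\partial_\tau v_n|_0\le C\lambda_n^ce_n,\qquad|\partial_\tau v_n|_s\le C_s\lambda_n^{\frac{12}{11}s+c}.\tag{5.4}$$
We choose $L\ge c+1+\frac32(q+1)$. Then the second bound in (5.2) also holds for $l=n$.

By (5.3), $\|\partial_\tau u_n\|_{r+2}$ and $\|\partial_\tau u_{n+1}\|_{r+2}$ are small. Taylor's formula gives
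$$e_{n+1}\lesssim\|S_{\lambda_{n+1}}\partial_\tau v_n\|_{r+2}^2+\|(1-S_{\lambda_{n+1}})\partial_\tau v_n\|_{r+2}.$$
Use (5.1), (5.4) and $\frac{12}{11}-\frac32<-\frac13$. With $c_1=2c+33(r+3)$, we find for all large $s$ that
$$e_{n+1}\le C\lambda_n^{c_1}e_n^2+C_s\lambda_n^{c_1-s/3}.\tag{5.5}$$

Require also $L\ge2c_1+2$, and fix $s$ with $s/3\ge c_1+\frac32L+1$. Then take $\lambda_0$ large, and finally $\varepsilon'$ so small that $e_0\le\lambda_0^{-L}$. This closes the induction.

Only finitely many norms of $a,b,\bar\eta,f_*$ were used, and their number depends only on $m$ and $\sigma$. This fixes $k$. By (5.3), $\|\partial_\tau u_n\|_m\le C\lambda_0^{-1}$, which is as small as we wish.

**Smoothness.** Inequality (5.5) holds for every large $s$. So if $e_n=O(\lambda_n^{-L'})$ with $L'\ge L$, then $e_n=O(\lambda_n^{-L'-2/3})$. Hence $e_n$ decays faster than every power of $\lambda_n$. By (5.1) and (5.4), $\partial_\tau u_n$ converges in every norm of $\mathcal Y$. The limit satisfies $\Psi(u)=0$. ∎

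## 6. Ill-posedness

*Proof of Theorem 2.3.* For $R\in\mathbb N$, let $\mathscr E_R$ be the set of pairs $(\zeta_0,\zeta_1)$ for which the equation in (2.1) has a solution on $[0,1/R]$ with $W^{m,\infty}$ norm at most $R$ and $J\ge1/R$. By Arzelà–Ascoli, $\mathscr E_R$ is closed. It suffices to show that it has empty interior.

Let $\bar\zeta$ and $\zeta$ be two such solutions, and define $X$ as in Lemma 3.3. All norms below are in $L^2(w^\sigma)$. The constants depend on $R$ but not on the two solutions.

**A growth estimate.** Since $\pi(wX)=w\pi X+\gamma wX^\perp$, formula (3.2) gives
$$Q(X,wX)=\frac1\gamma\int w^\sigma\big((\pi X)^2+\gamma X^\perp\pi X+(\sigma+1)\beta(X^\perp)^2\big)dy\ge\frac1{2\gamma}\|\pi X\|^2-C\|X\|^2.\tag{6.1}$$
This identity and the symmetry of $Q$ extend to $\sigma=0$ by letting $\sigma\downarrow0$.

Let $\chi=1-w/(2\max w)$, and put
$$Y=\langle\chi GX,X\rangle,\quad H=\langle\chi GX_t,X\rangle,\quad K=\langle GX_t,X_t\rangle,\quad K_\chi=\langle\chi GX_t,X_t\rangle,$$
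$$W=-Q(X,X)-K,\qquad\Pi=\|\pi X\|^2.$$
Then $K_\chi\le K\le2K_\chi$, $H^2\le YK_\chi$ and $|Y'-2H|\le CY$. Test (3.7) with $X_t$ and with $\chi X$, using (6.1) in the second case. For some $c_0>0$ we obtain
$$W'\ge-C_0(Y+K+\Pi),\qquad H'\ge K_\chi+K+W+c_0\Pi-C(Y+\sqrt{YK}).\tag{6.2}$$
Let $\Gamma=\max(C_0+1,C_0/c_0)$ and $\mathcal I=W+\Gamma H$. Then
$$\mathcal I'\ge\Gamma W+K-C(Y+\sqrt{YK})\ge\Gamma\mathcal I-CY.\tag{6.3}$$

Suppose $Y(0)>0$, $W(0)\ge0$, and $h:=H/Y$ is large at $t=0$. As long as $h$ exceeds a large constant $h_*$, the function $Y$ increases. Since $\mathcal I(0)\ge0$, (6.3) gives $\mathcal I\ge-CY$ on that interval. Inserting this in (6.2), we get
$$H'\ge2K_\chi-C(Y+\sqrt{YK_\chi}).$$
With $z=\sqrt{K_\chi/Y}\ge h$, it follows that
$$h'\ge2z^2-Cz-C-2h^2-Ch\ge-C_1h,$$
because $2z^2-Cz$ is increasing for $z\ge h_*$. So, if $h(0)$ is large enough, then $h\ge h(0)e^{-C_1/R}>h_*$ on all of $[0,1/R]$. Therefore
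$$Y(1/R)\ge Y(0)\,e^{c\,h(0)}.\tag{6.4}$$

**Choice of data.** Fix $y_*\in\partial\Omega$ with inward unit normal $\mathbf e$. Choose a smooth divergence-free field $\psi$, supported in $|z-\mathbf e|<\frac12$, with $\psi\cdot\mathbf e\not\equiv0$. For large $n$ put
$$\psi_n(y)=w^{-(\sigma+1)/\gamma}\,\psi(n(y-y_*)).$$
Then $\pi\psi_n=0$, and $w\sim1/n$ on the support of $\psi_n$. Formula (3.2) holds for compactly supported fields even when $\sigma=0$. Since $\beta<0$, it gives
$$-Q(\psi_n,\psi_n)\ge c_2^2\,n\,\langle G(0)\psi_n,\psi_n\rangle$$
for some $c_2>0$. Perturb the data of $\bar\zeta$ so that
$$X(0)=e^{-n^{1/4}}\psi_n,\qquad X_t(0)=c_2\sqrt n\,X(0).$$
These perturbations are smooth and tend to zero in $C^\infty$. They satisfy $W(0)\ge0$, $h(0)=c_2\sqrt n$ and $Y(0)\ge n^{-C}e^{-2n^{1/4}}$.

If the perturbed data lay in $\mathscr E_R$ for infinitely many $n$, then (6.4) would give $Y(1/R)\to\infty$. This contradicts the bound $Y\le C_R$. Hence no point of $\mathscr E_R$ is interior. ∎

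## 7. Degenerate Affine Motion

*Proof of Proposition 2.4.* In the label variable $y$, sound in the affine motion travels at speed at most
$$v(t)=C(\det A)^{(1-\gamma)/2}|A^{-1}|.$$
Fix $t_0$ with $\int_{t_0}^\infty v<\frac14$. Let $e$ be as in Lemma 1.1(b), and let $\chi$ be a smooth function equal to $\pm1$ on $|y\mp e/2|\le\frac14$. For $t_1>t_0$ put
$$V=\frac{A(t_1)e}{2(t_1-t_0)},\qquad\zeta(t_0)=A(t_0)y,\qquad\zeta_t(t_0)=A'(t_0)y-\chi(y)V.$$
As $t_1\to\infty$ we have $V\to0$. By time reversal and Theorem 2.2(i), these data can be evolved back to $t=0$, where they converge in $C^\infty$ to the affine datum.

Suppose the resulting solution is global and smooth. The maps $A(t)y\mp(t-t_0)V$ are also solutions, by Galilean invariance. Away from vacuum, (1.1) is symmetric hyperbolic, so classical solutions are unique in the acoustic domain of determinacy [5, Ch. 5]. Thus
$$\zeta=A(t)y\mp(t-t_0)V\qquad\text{for }|y\mp e/2|\le\tfrac14-\int_{t_0}^tv .$$
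In particular $\zeta(t_1,e/2)=\zeta(t_1,-e/2)=0$. This contradicts injectivity.

For examples, take the pancake motions of [21]. Let $A=\operatorname{diag}(\ell,\ell,r)$, where
$$\ell=t+\delta\int_t^\infty(s-t)\,\ell^{1-2\gamma}r^{1-\gamma}ds,\qquad r=1+\delta\int_t^\infty(s-t)\,\ell^{2-2\gamma}r^{-\gamma}ds.$$
For $\gamma>2$ and large $t$, this system is a contraction for $(\ell-t,r-1)$ in the supremum norm. Its solution solves (1.3) and extends to all times. It is of type (b), and $v=O(t^{1-\gamma})$ is integrable. ∎

## Appendix A. Smoothing Operators

There is a Schwartz function $\varphi$ supported in $[1,\infty)$, with integral one and all higher moments zero. To obtain it, take the multiplicative convolution of the kernel in [22, Ch. VI, §3.2] with a bump function on $(1,2)$ of integral one.

Put $k_\theta(h)=\theta\varphi(\theta h)\chi(h)$, where $\chi$ is a cutoff equal to one near $0$ with small support. Then for all $l$ and $n$,
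$$\int k_\theta h^l\,dh=\delta_{l0}+O(\theta^{-n}),\qquad\int|k_\theta||h|^l\,dh\lesssim\theta^{-l}.\tag{A.1}$$

We use a partition of unity. In a boundary chart $(y^1,y^2,w)$ with $\mathbf n=\partial_w$, set
$$S_\theta v=\int k_{\theta^{11}}(h_4)\prod_{i=0}^3k_\theta(h_i)\;v(\tau-h_0,\,y^1+h_1,\,y^2+h_2,\,e^{h_3}w+h_4)\,dh .$$
In interior charts use ordinary translations at scale $1/\theta$. The operator commutes with $\partial_\tau$ and preserves vanishing for $\tau\le0$.

Under the integral, $\partial_\tau,\partial_1,\partial_2,w\partial_w$ act as $-\partial_{h_0},\partial_{h_1},\partial_{h_2},\partial_{h_3}$, and $\partial_w$ acts as $e^{h_3}\partial_{h_4}$. Integration by parts gives the first estimate in (5.1).

For the second, write $S_\theta=S'S''$, where $S''$ averages in $h_4$ only. Then
$$v-S_\theta v=(v-S'v)+S'(v-S''v).$$
Ordinary derivatives commute with $S''$. They commute with $S'$ up to powers of $e^{h_3}$ in the kernel. Taylor expansion in $h$ and (A.1) give
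$$\|v-S'v\|_k\lesssim\theta^{11k-s}|v|_s,\qquad\|v-S''v\|_k\lesssim\theta^{-11(\lfloor s/11\rfloor-k)}|v|_s .$$
This proves (5.1). ∎
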